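\documentclass{amsart}
\usepackage{amssymb,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathrm{A}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ft}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\rLP}{r_{\mathrm{LP}}}

\title[The sign uncertainty principle in high dimensions]
{The sign uncertainty principle to all orders\\ in high dimensions via Airy functions}
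\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal constants $\bA_+(d)$ and $\bA_-(d)$ in the sign
uncertainty principles of Bourgain--Clozel--Kahane and Cohn--Gon\c{c}alves up to
an error smaller than every power of $1/d$. Previously only the leading term
$\sqrt d/\pi$ was known. We show that $\bA_\pm(d)^2$ has a complete asymptotic
expansion in powers of $d^{-1/3}$, and we compute its first four terms. The
second involves the first zero of the Airy function, and the third shows that
$\bA_-(d)^2-\bA_+(d)^2\to2/\pi$. The lower bound comes from an approximate
summation formula with nodes at Airy zeros, and the upper bound from
eigenfunctions modeled on the square of the Airy function. We also prove that
the optimal radius in the Cohn--Elkies bound for sphere packing agrees with
$\bA_-(d)$ to all orders, which determines that bound up to a factor $1+o(1)$.
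\end{abstract}

\maketitle

\section{Introduction}

The signs of a function and of its Fourier transform constrain each other.
Bourgain, Clozel, and Kahane \cite{BCK} discovered that if both are nonpositive
at the origin, then one of them must take a negative value at a definite
distance from it, unless they vanish identically. Cohn and Gon\c{c}alves
\cite{CG} found a companion principle with opposite signs, which is tied to
sphere packing. This paper computes how large the distance must be when the
dimension is high.

Write $\ft f(w)=\int_{\R^d}f(x)e^{-2\pi i\langle x,w\rangle}\,dx$. If
$f\colon\R^d\to\R$ is nonnegative, or nonpositive, outside some ball about the
origin, let $r(f)$ be the infimum of the radii of such balls. For $s=\pm1$, let
$\A_s(d)$ consist of the continuous functions $f$ for which
\begin{enumerate}
\item $f$ and $\ft f$ are real-valued and integrable,
\item $f\ge0$ outside some ball and $\ft f(0)\le0$, and
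\item $s\ft f\ge0$ outside some ball and $sf(0)\le0$.
\end{enumerate}
The sign uncertainty constants are
\[
\bA_s(d)=\inf_{f\in\A_s(d)\setminus\{0\}}\sqrt{r(f)r(\ft f\,)}.
\]
By \cite[Theorem~3]{GOS} and \cite[Theorem~1.4]{CG}, the infimum is attained by
a radial function $g$ with $\ft g=sg$ and $g(0)=0$.

The main theorem of \cite{CG} is that $\bA_+(12)=\sqrt2$. It is proved by
matching a summation formula with an eigenfunction that vanishes at its nodes,
both obtained from modular forms. The other known values are $\bA_-(d)$ for
$d=1$, $2$, $8$, and $24$, which come from sharp sphere packing bounds
\cite{CE,O2,V,CKMRV}. In general $\bA_s(d)$ has order $\sqrt d$ \cite{BCK,CG}.
Edwin \cite{E} improved the original lower bound, and Lee \cite{L} extended the
twelve-dimensional construction to show that
$\bA_+(d)^2\le2\lfloor d/16\rfloor+2$ when $4\mid d$. The strongest result in
high dimensions is the recent theorem of OpenAI
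\cite[Chapter~1, Theorem~1.2]{O1} that
\[
\bA_s(d)=(1/\pi+o(1))\sqrt d,
\]
which settled conjectures from \cite{CG,ACHLT}. It does not specify the $o(1)$
term.

We show that a matching summation formula and eigenfunction exist in every large
dimension, up to errors smaller than any prescribed power of $1/d$. Let
$-a=-2.3381\ldots$ be the largest zero of the Airy function $\Ai$, and set
\begin{align*}
\alpha&=(\pi^2/6)^{1/3}a=2.7600\ldots,\\
\kappa&=\log4+\int_0^\infty\log\left(\frac{y^2\sinh y}{6(\sinh y-y)}\right)
\frac{\cosh y}{\sinh^2y}\,dy=1.8364\ldots.
\end{align*}

\begin{theorem}\label{thm:main}
Let $s=\pm1$. There are real numbers $\gamma_{s,2},\gamma_{s,3},\dots$ such that
for each $n\ge2$,
\begin{align*}
\pi^2\bA_s(d)^2&=d+2\alpha d^{1/3}-2\kappa-(1+s)\pi+\frac{36}{25}\alpha^2d^{-1/3}\\
&\qquad+\sum_{k=2}^{n-1}\gamma_{s,k}d^{-k/3}+O_n\big(d^{-n/3}\big)
\end{align*}
as $d\to\infty$.
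\end{theorem}

The proof gives a recursion for all the coefficients. Cohn and Gon\c{c}alves
noticed in their data that $\bA_+(d)$ is close to $\bA_-(d-4)$, with equality for
$d=12$, and they left this shift unexplained. Theorem~\ref{thm:main} shows that
the two problems do differ by a shift in the dimension, and that its limiting
value is $2\pi$.

\begin{corollary}
We have $\bA_-(d)^2-\bA_+(d)^2=2/\pi+O(d^{-2/3})$. For all large $d$,
\[
\bA_-(d-7)<\bA_+(d)<\bA_-(d-6).
\]
\end{corollary}

Our second theorem concerns sphere packing. Let $\rLP(d)$ be the infimum of
$r(f)$ over all $f$ such that $f$ and $\ft f$ are real-valued and integrable,
$f(0)=\ft f(0)=1$, $\ft f\ge0$ everywhere, and $f\le0$ outside some ball. The
linear programming bound (\cite{CE} and \cite[Theorem~3.3]{CZ}) says that no
sphere packing in $\R^d$ has density greater than the volume $\mathrm{LP}_d$ of a
ball of radius $\rLP(d)/2$. Passing from $f$ to $\ft f-f$ shows that
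$\bA_-(d)\le\rLP(d)$ (see \cite[Section~1]{CG}), and Cohn and Elkies
\cite[Conjecture~7.2]{CE} conjectured equality. It is proved in \cite{O1} that
$\rLP(d)/\bA_-(d)\to1$, so that $\mathrm{LP}_d=(e/2\pi)^{d/2}e^{o(d)}$.

\begin{theorem}\label{thm:LP}
For every $n$, we have $\rLP(d)=\bA_-(d)+O_n(d^{-n})$. In particular,
\[
\mathrm{LP}_d=\frac{e^{-\kappa}+O(d^{-1/3})}{\sqrt{\pi d}}
\left(\frac{e}{2\pi}\right)^{d/2}e^{\alpha d^{1/3}}.
\]
\end{theorem}

Here is the informal reason for the Airy function. In the variable
$u=\log(\pi|x|/\sqrt d)$, the mass of a radial eigenfunction can oscillate with
frequency $yd/\pi$ only where $u\ge\frac12\log(\frac y2\coth\frac y2)$. This
boundary is nearly a parabola for small $y$, so $u=0$ is a turning point. In the
rescaled variable $X=(6d^2/\pi^2)^{1/3}u$, our functions resemble
$\Ai(-X)^2/(X-a)$, and our summation formula resembles Gauss quadrature at the
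zeros of $\Ai(-X)$. This local picture accounts for $\alpha$, while $\kappa$ and
the dependence on $s$ involve all frequencies.

Several ingredients are borrowed. From \cite{O1} we take the use of the Mellin
transform on the full critical strip, the idea of multiplying the Mellin
transform of a Gaussian by a symmetric factor to reach the radius $\sqrt d/\pi$,
and the use of saddle points to control signs. (Mellin transforms of auxiliary
functions were studied earlier in \cite{CM}.) The plan of the proof and the
dilation argument in Section~\ref{sec:lower} follow \cite{CG}. Gauss quadrature
was applied to a polynomial version of the problem in \cite{CDG}, and composing
$\Ai$ with a change of variables is the classical treatment of turning points
\cite{Ol}. No result of \cite{O1} is assumed.

Section~\ref{sec:tools} sets up the analytic tools. We prove the lower bound in
Theorem~\ref{thm:main} in Section~\ref{sec:optimality}, the upper bound in
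Section~\ref{sec:construction}, and Theorem~\ref{thm:LP} in Section~\ref{sec:LP}.
Section~\ref{sec:numerics} compares the expansion with numerical data and says
what remains open.

\section{The Mellin transform and the Airy function}\label{sec:tools}

From now on $s$ is fixed, $d$ is large, and $c$ and $C$ denote positive constants
independent of $d$. We regard radial functions as functions of the radius, and
set
\[
h=\pi/d,\qquad R=\sqrt d/\pi,\qquad\eps=(h^2/6)^{1/3}.
\]
We write $\theta=x+iy$, $\jy=1+|y|$, and $F^\sharp(\theta)=F(\pi-\theta)$.

\subsection{A functional equation in a strip}

For $|x|<\pi$, let
\begin{equation}\label{eq:V}
V(\theta)=\frac12\log\left(\frac\theta2\cot\frac\theta2\right)
=-\int_0^\infty\frac{\cosh(t\theta)-1}{t(e^{\pi t}+1)}\,dt.
\end{equation}
(To check the second equality, differentiate and use the partial fraction
expansion of $1/\sin\theta$.) Let
\[
\varphi(\theta)=-\int_0^\theta V(t)\,dt,\qquad S=\varphi+\theta V,\qquad v(y)=V(iy).
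\]
Then $V$ is even, $\varphi$ and $S$ are odd, $S'=\theta V'$, and
\[
\varphi''=-V'=\frac12\left(\frac1{\sin\theta}-\frac1\theta\right)
=\frac{\theta}{12}+\frac{7\theta^3}{720}+\cdots.
\]
On $[0,\pi)$ the function $V$ decreases from $0$ to $-\infty$, and
$S(x)\le-x^3/36$. On $[0,\infty)$ the function $v$ increases, with
$v(y)\ge c\log(1+y^2)$ and $v(y)=\frac12\log(y/2)+o(1)$ as $y\to\infty$.
Integrating \eqref{eq:V} and using $\sinh(tx)\ge tx$ gives
\begin{equation}\label{eq:decay}
\Re\varphi(x+iy)\le\varphi(x)-xv(y)\qquad(0\le x<\pi).
\end{equation}

Let $\Gamma^*(z)=\Gamma(z)/(\sqrt{2\pi}\,z^{z-1/2}e^{-z})$, and define
\[
\Phi(\theta)=e^{\varphi(\theta)/h}\,(1-\theta/\pi)^{-1/2}\,
\Gamma^*\Big(\frac{\pi-\theta}{2h}\Big).
\]
By Stirling's formula, the last factor has an asymptotic series in
$h/(\pi-\theta)$ with constant term $1$. For a radial function $f$, put
$G_f(u)=(Re^u)^df(Re^u)$, so that $\int_{\R^d}f=|S^{d-1}|\int_\R G_f$. Finally,
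let
\[
\cL G(\theta)=\int_\R G(u)e^{-\theta u/h}\,du,\qquad
I[U](u)=\frac1{2\pi ih}\int_{x-i\infty}^{x+i\infty}
\Phi(\theta)U(\theta)e^{\theta u/h}\,d\theta.
\]

\begin{lemma}\label{lem:mellin}
\textup{(1)} Let $g$ be radial, with $\ft g=sg$ and $\|G_g\|_1=1$. Then
$U=\cL G_g/\Phi$ is holomorphic for $0<x<\pi$, extends continuously to the closed
strip, and satisfies $U^\sharp=sU$ and $|U|\le C\jy^{1/2}$. In particular,
\begin{equation}\label{eq:apriori}
|\cL G_g|\le C|e^{\varphi/h}|\qquad(0\le x\le\pi/2).
\end{equation}

\textup{(2)} Let $U$ be holomorphic and $O(\jy^{-2})$ for $0\le x\le\pi$, and
real on the real axis. If $I[U]$ and $I[U^\sharp]$ are integrable, then they
equal $G_f$ and $G_{\ft f}$ for a radial function $f$ such that $f$ and $\ft f$
are real-valued and integrable.
\end{lemma}

\begin{proof}
Let $\gamma(z)=\pi^{-z/2}\Gamma(z/2)$ and $M_f(z)=\int_0^\infty f(r)r^{z-1}\,dr$.
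Pairing $f$ with Gaussians of all widths gives the classical identity
\[
M_{\ft f}(z)/\gamma(z)=M_f(d-z)/\gamma(d-z).
\]
It holds for $0<\Re z<d$ if $f,\ft f\in L^1$, and by density it holds on
$\Re z=d/2$ for all radial $f\in L^2$. With $z=\theta/h$, we have
$\cL G_f(\theta)=R^zM_f(d-z)$. The logarithmic derivative of
$\Phi(\theta)/(R^z\gamma(d-z))$ with respect to $\theta$ is
\[
\frac1{2h}\log\frac{(\pi-\theta)\tan(\theta/2)}{\theta},
\]
which changes sign under $\sharp$. Hence this quotient is invariant under
$\sharp$, and the identity becomes $\cL G_{\ft f}/\Phi=(\cL G_f/\Phi)^\sharp$.

In (1) this gives $U^\sharp=sU$. For fixed $d$, the function $U$ is continuous
and of polynomial growth for $0\le x\le\pi/2$, and so on the whole strip. Since
$|\Phi(iy)|\asymp\jy^{-1/2}$, the bound for $U$ holds on both boundary lines. The
Phragm\'en--Lindel\"of principle for $U/(1+\theta)^{1/2}$ gives it inside.

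In (2) the integrals do not depend on $x\in[0,\pi)$, by \eqref{eq:decay}. Taking
$x=\pi/2$ and using Plancherel's theorem shows that they come from radial
functions in $L^2$, to which the identity applies.
\end{proof}

\subsection{A splitting lemma}

Define
\[
q=12\varphi''/\theta,\qquad\xi=\theta\big({-3S}/(4\theta^3)\big)^{1/3},
\]
so that $\frac43\xi^3=-S$. The even functions $q$, $\xi/\theta$, and
$\xi'=\theta^2q/(48\xi^2)$ are positive on the imaginary axis. As $|y|\to\infty$
with $x$ bounded, they are asymptotic to positive multiples of $|y|^{-2}$,
$|y|^{-2/3}$, and $|y|^{-2/3}$. We can therefore fix $\delta\in(0,1/4)$ so that
all three are holomorphic and nonzero, with arguments in $[-\pi/16,\pi/16]$, on
the closure of
\[
\Sigma=\{\theta:|x|<3\delta\}.
\]

On the quadrant $\Pi=\{\theta\in\Sigma:x\ge0,\ y\ge0\}$ we then have
\begin{equation}\label{eq:sector}
-\pi/16\le\arg\varphi''\le9\pi/16\qquad(\theta\ne0).
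\end{equation}
Integrating $V'$ along segments shows that $V$ is injective on $\Pi$. The partial
fraction expansion of the cotangent shows that $\Im V<0$ in the interior of
$\Pi$. It follows by symmetry that $V$ identifies only the points $\pm\theta$ of
$\Sigma$. Thus \emph{even holomorphic functions on $\Sigma$ are holomorphic
functions of $u=V(\theta)$}, and we use the same letter for both. The points
$u=V(x)\le0$ correspond to real $\theta$, and the points $u=v(y)\ge0$ to
imaginary $\theta$.

Our coefficients will depend on a cutoff parameter $\tau\in[0,1]$. Let $\cE$ be
the algebra of families $F(\theta;\tau)$ that are holomorphic on $\Sigma$, real
on the real axis, and satisfy
\begin{equation}\label{eq:class}
|F(\theta;\tau)|\le C\jy^C,\qquad
|F(\theta;\tau)-F(\theta;0)|\le C\tau\jy^Ce^{|y|/2}
\end{equation}
on each closed substrip. Let $\cM=\bigcup_k\theta^{-k}\cE$. Both algebras are
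closed under differentiation, and $1/\xi,1/\varphi''\in\cM$. An odd element of
$\cE$ divided by $\xi$ or $V'$ is an even element of $\cE$.

\begin{lemma}\label{lem:split}
Let $F_1,F_2\in\cM$, and choose a parity, even or odd. There is a family $K$ of
meromorphic functions on $-3\delta<x<\pi+3\delta$, with no poles except at $0$
and $\pi$, such that $K-F_1$ and $K^\sharp-F_2$ lie in $\cE$ and have the chosen
parity. It is real on the real axis and satisfies \eqref{eq:class} on closed
substrips away from the poles. If $F_1=F_2$, then $K=K^\sharp$.
\end{lemma}

\begin{proof}
Let $P_1$ and $P_2$ be the principal parts of $F_1$ and $F_2$ at $0$. Including
$P_1+P_2^\sharp$ in $K$ reduces us to the case $F_1,F_2\in\cE$.

For odd parity, let $\Re K$ be the Poisson integral in $0<x<\pi$ with boundary
values $\Re F_1$ on the left and $\Re F_2^\sharp$ on the right. These values are
even in $y$, so we can take $K$ real on the real axis. For even parity, prescribe
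$\Im K$ in the same way; the boundary values are now odd in $y$, and we normalize
$K(\pi/2)=0$. The real (respectively, imaginary) parts of $K-F_1$ and
$K^\sharp-F_2$ vanish on the imaginary axis, so Schwarz reflection extends these
functions to odd (respectively, even) functions on $\Sigma$.

The Poisson kernel decays like $e^{-|y|}$, so the harmonic function inherits both
bounds in \eqref{eq:class}. Interior gradient estimates and integration from
$\pi/2$ transfer them to $K$. The last assertion follows from the symmetry of the
construction.
\end{proof}

We apply the lemma first, with odd parity, to two copies of
\[
F_0=\log\frac{\chi\,q^{1/2}}{1-\theta/\pi}\in\cE,\qquad\text{where}\quad
\chi=\frac1{1+\tau\cos(\theta/2)},
\]
and call the result $K_0$. Since $F_0'$ is bounded on $\Sigma$, the Poisson
integral satisfies $\Re K_0(\theta)=\Re F_0(iy)+O(1)$ for $0\le x\le\pi$. Let
$B=1$ if $s=-1$, and $B=\tan(\pi/4-\theta/2)$ if $s=1$. Then $B^\sharp=-sB$, and
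$\log B$ is odd and bounded on $\Sigma$. Define
\[
b=K_0-F_0+\log B,\qquad
T=\big(\theta(1-\theta/\pi)/12\big)^{1/2}e^{K_0}B.
\]
Thus $b$ is an odd element of $\cE$ with bounded real part. For $0<x<\pi$,
\begin{equation}\label{eq:T}
T^\sharp=-sT,\qquad|T|\asymp|B|\,|\theta(\pi-\theta)|^{1/2}\jy^{-2}\chi(iy),
\end{equation}
and for $0<x<3\delta$,
\begin{equation}\label{eq:T2}
T=(1-\theta/\pi)^{-1/2}(\varphi'')^{1/2}\chi e^b.
\end{equation}

\subsection{Airy asymptotics}

Fix an integer $N\ge10$ and a small number $\eta>0$, and set
\[
Y=d^\eta,\qquad\sigma=Y^{-5},\qquad\tau=e^{-Y/4}.
\]
Then $\chi=1+O(\tau)$ for bounded $y$, while $\chi=O(e^{-Y/4})$ for $|y|\ge Y$.
Constants may now depend on $N$ and $\eta$, except that exponents written as
$Y^C$ depend only on $N$. We write $P\lesssim Q$ for $P=O(Y^CQ)$. We choose
$\eta$ so that each of the finitely many powers $Y^C$ that occur is at most
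$h^{-1/10}$. A quantity is \emph{negligible} if it is $O(h^n)$ for every $n$. The
notation $P\sim\sum h^kP_k$ means that $P-\sum_{k<n}h^kP_k\lesssim h^n$ for
$n\le N+1$, and likewise for series in $h^{1/3}$.

Let $\zeta_1=b/(2\xi)$, and let $\zeta_2,\zeta_3,\dots$ be even elements of
$\cE$, to be chosen in Proposition~\ref{prop:sum}. Put
\[
\zeta=\xi^2+\sum_{k=1}^Nh^k\zeta_k,\qquad Z=h^{-2/3}\zeta,\qquad
E=\frac{\Bi(Z)}{\Ai(Z)}+i\sgn(\Im u).
\]
On closed substrips of $\Sigma$, for $|y|\le4Y$, we have
\begin{equation}\label{eq:monotone}
\frac{d\zeta}{du}=-\frac{\theta}{2\xi}+o(1),\qquad\text{and so}\quad
\Re\frac{d\zeta}{du}\le-c.
\end{equation}

We recall some standard facts \cite[\S\S9.2, 9.7]{DLMF}. Let
$\Theta=\frac43Z^{3/2}$, with the principal branch. As $Z\to\infty$,
\begin{equation}\label{eq:airy}
\begin{aligned}
2\sqrt\pi Z^{1/4}\Ai(Z)&=e^{-\Theta/2}[1]&&(|\arg Z|\le3\pi/4),\\
2\sqrt\pi Z^{1/4}\Ai(Z)&=e^{-\Theta/2}[1]+ie^{\Theta/2}[1]&&(3\pi/4\le\arg Z\le\pi),\\
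\sqrt\pi Z^{1/4}(\Bi-i\Ai)(Z)&=e^{\Theta/2}[1]&&(-\pi/4\le\arg Z\le\pi),
\end{aligned}
\end{equation}
where each $[1]$ has a real asymptotic series in $1/\Theta$ with constant term
$1$, the same series for both occurrences of $e^{-\Theta/2}$. The conjugate
formulas hold in the conjugate sectors. In particular, for all $Z$,
\begin{equation}\label{eq:crude}
|\Ai(Z)|^2+|\Ai(Z)/(Z+a)|^2\le C|e^{-\Theta}|.
\end{equation}

Suppose $\sigma/2\le x\le\delta$ and $|y|\le3Y$. Integrating $\xi'$ horizontally
gives $\Re\xi\gtrsim1$. Hence $|Z|\gtrsim h^{-2/3}$ and $\pi-|\arg Z|\gtrsim1$,
so the extra term in the second line of \eqref{eq:airy} is negligible relative to
the main term. Expanding $\Theta=-S/h+b+\cdots$ by the binomial series yields
\begin{align}
4\pi h^{-1/3}e^{-S/h}\Ai(Z)^2&\sim\xi^{-1}e^{-b}\Big(1+\sum_{k\ge1}h^k(*)\Big),
\label{eq:Ai2}\\
e^{S/h}E&\sim2e^{b}\Big(1+\sum_{k\ge1}h^k\big(2\xi\zeta_{k+1}+(*)\big)\Big).
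\label{eq:E}
\end{align}
Here each $(*)$ lies in $\cM$, and in \eqref{eq:E} it depends only on
$\zeta_1,\dots,\zeta_k$. In these two formulas $\zeta_k$ is read as $0$ for
$k>N$.

\subsection{Saddle points}

Both $I$ and $\cL$ lead to integrals with the phase
\[
\Psi(\theta,t)=\varphi(\theta)+\theta V(t)-S(t)
=\varphi(\theta)-\varphi(t)-(\theta-t)\varphi'(t),
\]
which has a saddle point at $\theta=t$ in either variable.

\begin{lemma}\label{lem:paths}
\textup{(1)} Let $\Re t=\sigma$ and $|\Im t|\le2Y$. There is a path for $\theta$
from $\delta-iY^2$ to $\delta+iY^2$ in $0\le x\le\delta$ on which
$-\Re\Psi\gtrsim|\theta-t|^2$. If instead $0\le\Re t\le\sigma$ and
$Y\le|\Im t|\le2Y$, there is such a path with $\Re\Psi\le0$.

\textup{(2)} Let $\sigma\le x\le4\sigma$ and $0\le y\le Y$. There is a path for
$t$ in $\Pi$, beginning with the segment from $2\delta$ to $\delta$ and ending
with the segment from $2iY$ to $3iY$, on which $\Re\Psi\gtrsim|\theta-t|^2$.

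The paths have length $\lesssim1$. Except in the second case of \textup{(1)},
each contains a segment of length $\sigma/2$ centered at the saddle point, and
the rest of the path is at distance $\gtrsim1$ from that point.
\end{lemma}

\begin{proof}
By conjugation we may assume the saddle point is in $\Pi$. Taylor's formula gives
$\Psi=(\theta-t)^2\Lambda$ with
$\Lambda=\int_0^1(1-\lambda)\varphi''(t+\lambda(\theta-t))\,d\lambda$. For
$\theta,t\in\Pi$ of modulus at most $4Y$, the number $\Lambda$ lies in the sector
\eqref{eq:sector} and $|\Lambda|\ge c(|\theta|+|t|)Y^{-2}$. Therefore
\begin{equation}\label{eq:lines}
\mp\Re\Psi\ge c|\theta-t|^2(|\theta|+|t|)Y^{-2},
\end{equation}
with the upper sign if $\theta-t$ is parallel to $e^{3\pi i/8}$ and the lower
sign if it is parallel to $e^{-\pi i/8}$. We will also use
\begin{equation}\label{eq:vertical}
\partial_y\Re\Psi=\Im V(\theta)-\Im V(t),\qquad
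-Cx\le\Im V(\theta)\le0\quad(\theta\in\Pi),
\end{equation}
and the formula $\Lambda=(\theta+2t)/72+O(\sigma^3)$ for $\theta,t=O(\sigma)$.

(1) The path will be symmetric about the real axis. Suppose first that
$\Im t\ge\sigma$. Take the line through $t$ with direction $e^{3\pi i/8}$, from
where it enters $\Pi$ until it reaches $x=\delta$. There $\Re\Psi\le-cY^{-2}$.
Continue vertically to $\delta+iY^2$; by \eqref{eq:vertical}, this increases
$\Re\Psi$ by at most $C\sigma Y^2=CY^{-3}$. If the line enters $\Pi$ through the
imaginary axis, add the segment from that point down to $0$, along which
$\Re\Psi$ does not increase. For the mirror image, use
\[
\Re\Psi(\bar\theta,t)=\Re\Psi(\theta,t)+2y\Im V(t).
\]
The last term is nonpositive. When $\Re t=\sigma$, integrating $\varphi''$
horizontally gives $-\Im V(t)\gtrsim1$, which supplies the required gain for
$\theta$ near $t$.

If $0\le\Im t<\sigma=\Re t$, start with the segment from $\sigma-2i\sigma$ to
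$\sigma+2i\sigma$, on which $\Re\Lambda\ge c\sigma$. From its top, follow the
direction $e^{3\pi i/8}$ to $x=\delta$. On this ray
$3\pi/8\le\arg(\theta-t)\le\pi/2$ and $-\pi/16\le\arg\Lambda\le7\pi/16$, so
\eqref{eq:lines} still holds with the upper sign. Finish and reflect as before.

(2) Suppose first that $y\ge x$, and take the line through $\theta$ with
direction $e^{-\pi i/8}$. On the left, follow it to the imaginary axis and then
go up; there $\Re\Psi=\Re\varphi(\theta)+xv(\Im t)$ increases. On the right,
follow it until it meets the real axis or the line $\Re t=\delta$, and in the
latter case descend to $\delta$. A point $t$ at distance $\lambda\le Y$ below the
corner satisfies $\Re\Psi(\theta-i\lambda,t)\ge cY^{-2}$ by \eqref{eq:lines}, and
so $\Re\Psi(\theta,t)\ge cY^{-2}-C\sigma Y$ by \eqref{eq:vertical}. Then go along
the real axis to $2\delta$; there $\partial_t\Re\Psi=(t-x)\varphi''(t)>0$.

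If $y<x$, use the horizontal line through $\theta$ instead. To the left of
$\theta$ we have $\Re\Lambda\ge c\sigma$, and to the right
$|\arg\Lambda|\le5\pi/16$. The descent to $\delta$ changes $\Psi$ by only
$O(\sigma)$, and the rest is the same.
\end{proof}

Let $P$ be holomorphic and $\lesssim1$ in the disk of radius $\sigma/2$ about the
saddle point, and at most $h^{-C}\exp(Y^C)$ in modulus on the path. Laplace's
method \cite[Chapter~4]{Ol} on the two paths gives
\begin{align}
\frac1i\left(\frac{\varphi''(t)}{2\pi h}\right)^{1/2}
\int e^{\Psi(\theta,t)/h}P(\theta)\,d\theta&\sim\sum_{k\ge0}h^kD_kP(t),
\label{eq:lap1}\\
\big(2\pi h\varphi''(\theta)\big)^{-1/2}
\int e^{-\Psi(\theta,t)/h}P(t)V'(t)\,dt&\sim\sum_{k\ge0}h^k\widetilde D_kP(\theta).
\label{eq:lap2}
\end{align}
Here $D_0=\widetilde D_0=1$, and $D_k$ and $\widetilde D_k$ are differential
operators. Their coefficients are real polynomials in $1/\varphi''$ and the
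derivatives of $\varphi''$, so they lie in $\cM$. The expansions are uniform in
the sense defined above. Indeed, off the central segment the exponential is at
most $\exp(-cY^{-C}/h)$. On it, Taylor's theorem bounds the remainder
polynomially in $1/\sigma$, the bound for $P$, and the reciprocal of the constant
in Lemma~\ref{lem:paths}.

\section{Optimality}\label{sec:optimality}

\subsection{A summation formula}

By \eqref{eq:monotone}, $Z$ is a decreasing function of $u$ on
$[V(\sigma),v(2Y)]$, and it is positive at the left endpoint. Let
$u_1<u_2<\cdots$ be the zeros of $\Ai(Z)$ in this interval, so that $Z(u_1)=-a$,
and let
\[
c_j=\frac1{\Ai'(Z(u_j))^2\,|Z'(u_j)|},
\]
where $Z'=dZ/du$. There are $\lesssim h^{-1}$ zeros, $c_j\le Ch^{2/3}$, and
$c_1\asymp u_1\asymp h^{2/3}$. Choose $Y_1\in[Y,2Y]$ so that $\Bi(Z)$ vanishes at
$u_+=v(Y_1)$. Viewing $\chi$ as a function of $u$, define a positive measure on
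$[u_1,\infty)$ by
\[
\int G\,d\mu=\sum_{u_j<u_+}c_j\chi(u_j)G(u_j)
+\int_{u_1}^{u_+}(1-\chi)G\,du+\int_{u_+}^\infty G\,du.
\]

\begin{proposition}\label{prop:sum}
The families $\zeta_2,\zeta_3,\dots$ can be chosen, independently of $N$ and
$\eta$, so that for large $d$ every radial integrable function $g$ with
$\ft g=sg$ satisfies
\[
\left|\int_\R G_g\,du-\int G_g\,d\mu\right|\le h^{N-1}\|G_g\|_1.
\]
\end{proposition}

\begin{proof}
Let $G=G_g$, assume $\|G\|_1=1$, and let $U=\cL G/\Phi$. By \eqref{eq:decay} and
\eqref{eq:apriori}, Fourier inversion gives $G=I[U]$ on the lines $x=\sigma$ and
$x=\delta$. The first shows that
$|G(u)|\le Ch^{-1}e^{(\varphi(\sigma)+\sigma u)/h}$. Since
$S(\sigma)\le-\sigma^3/36$, the mass of $G$ to the left of $V(\sigma)$ is
negligible. The second shows that for real $u\le v(2Y)$, the function $G$ differs
negligibly from the entire function
\[
G^\flat(u)=\frac1{2\pi ih}\int_{\delta-iY^2}^{\delta+iY^2}\Phi Ue^{\theta u/h}\,d\theta,
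\]
because $v(y)-v(2Y)\ge\frac15\log y$ for $y\ge Y^2$. Moreover, $1-\chi$ is
negligible on $[V(\sigma),u_1]$. It therefore suffices to prove that
\[
\mathcal D:=\sum_{u_j<u_+}c_j\chi(u_j)G^\flat(u_j)-\int_{V(\sigma)}^{u_+}\chi G^\flat\,du
\lesssim h^{N-1/2}.
\]

Let $\mathcal C$ be the image under $V$ of the polygonal path through $-iY_1$,
$\sigma-iY_1$, $\sigma+iY_1$, and $iY_1$. It is a positively oriented simple
closed curve, which meets the real axis at $V(\sigma)$ and $u_+$. It lies within
$C\sigma$ of $[0,v(2Y)]$, whereas \eqref{eq:monotone} holds within $c/Y$ of this
interval, since $|V'|\asymp1/\jy$ away from $0$. Hence $\Im Z$ and $\Im u$ have
opposite signs on and inside $\mathcal C$. As the zeros of $\Ai$ are real, the
only zeros of $\Ai(Z)$ there are the points $u_j<u_+$. The Wronskian
$\Ai\Bi'-\Ai'\Bi=1/\pi$ shows that $\Bi(Z)/\Ai(Z)$ has residue $c_j/\pi$ at
$u_j$. For the term $i\sgn(\Im u)$ in $E$, we collapse both halves of
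$\mathcal C$ onto the real axis. The result is
\begin{equation}\label{eq:residue}
2i\mathcal D=\oint_{\mathcal C}\chi G^\flat E\,du.
\end{equation}

Consider the short side $u=V(t)$ with $t\in[iY_1,\sigma+iY_1]$; the other is its
conjugate. Lemma~\ref{lem:paths}(1) gives $G^\flat\lesssim h^{-1}|e^{S(t)/h}|$.
At $t=iY_1$, the condition $\Bi(Z)=0$ and \eqref{eq:airy} give
$ie^\Theta=1+o(1)$. Along the side, $d\Theta/dt=-(1+o(1))/(2h)$. Thus
$|e^\Theta|$ decreases, and its argument changes by $o(1)$ as long as
$|e^\Theta|\ge1/2$. So $1+ie^\Theta$ stays away from zero, and \eqref{eq:airy}
gives $|E|\le C|e^\Theta|\le C|e^{-S(t)/h}|$. Since $\chi$ is negligible here, so
is the contribution of the short sides to \eqref{eq:residue}.

On the long side $u=V(t)$ with $\Re t=\sigma$, we use \eqref{eq:E} for $E$. For
$G^\flat$ we use \eqref{eq:lap1} with the amplitude $P=\Phi Ue^{-\varphi/h}$,
which is bounded by \eqref{eq:apriori}. The factors $e^{\pm S/h}$ cancel, leaving
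\[
\sqrt{2\pi h}\,\chi G^\flat EV'\sim-2\chi e^b(\varphi'')^{1/2}
\Big(1+\sum_{k\ge1}h^k\big(2\xi\zeta_{k+1}+(*)\big)\Big)\sum_{k\ge0}h^kD_kP.
\]
Integrate by parts to remove all derivatives from $P$. The boundary terms are
negligible because of $\chi$, and the logarithmic derivative of
$\chi e^b(\varphi'')^{1/2}$ lies in $\cM$. Inserting Stirling's series and
\eqref{eq:T2}, we find that up to an error $\lesssim h^N$,
\begin{equation}\label{eq:dual}
-i\sqrt{2\pi h}\,\mathcal D=\int_{\sigma-iY_1}^{\sigma+iY_1}
UT\Big(1+\sum_{k=1}^{N-1}h^k(2\xi\zeta_{k+1}+F_k)\Big)\,d\theta.
\end{equation}
Here $F_k\in\cM$ is determined by $\zeta_1,\dots,\zeta_k$, and does not depend on
$g$, $N$, or $\eta$.

We now choose the $\zeta_k$ recursively. Lemma~\ref{lem:split} provides
$K_k=K_k^\sharp$ such that $K_k-F_k$ is an odd element of $\cE$, and we set
\begin{equation}\label{eq:recursion}
\zeta_{k+1}=(K_k-F_k)/(2\xi).
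\end{equation}
The integrand in \eqref{eq:dual} becomes $UT(1+\sum h^kK_k)$. It is holomorphic
for $0<x<\pi$, and it changes sign under $\sharp$ because $U^\sharp=sU$ and
$T^\sharp=-sT$. Move the segment to $x=\pi/2$; the horizontal pieces are
negligible by \eqref{eq:T}. On that line the integrand is odd in $y$, so its
integral is zero.
\end{proof}

\subsection{The first node}

\begin{lemma}\label{lem:node}
There are real numbers $\beta_2,\beta_3,\dots$, depending only on $s$, such that
$u_1=\sum_{k=2}^{3N-1}\beta_kd^{-k/3}+O(h^N)$. The first three are
\[
\beta_2=\alpha,\qquad\beta_3=-\kappa-\frac{(1+s)\pi}2,\qquad\beta_4=-\frac7{25}\alpha^2.
\]
\end{lemma}

\begin{proof}
The point $u_1$ solves $\zeta=-ah^{2/3}$. By \eqref{eq:class} and
\eqref{eq:monotone}, replacing $\tau$ with $0$ changes it negligibly. For
$\tau=0$, the implicit function theorem makes the solution analytic in $h^{1/3}$,
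and its Taylor coefficients through order $h^N$ do not change when $N$ increases.
This proves the first assertion.

The Taylor series of $S$ and $V$ give
\[
\xi^2=48^{-2/3}\theta^2\Big(1+\frac{7\theta^2}{150}+\cdots\Big),\qquad
u=-\frac{\theta^2}{24}\Big(1+\frac{7\theta^2}{120}+\cdots\Big).
\]
Hence $6^{-1/3}\zeta=-u-\frac7{25}u^2+hb'(0)+O(|u|^3+h|u|+h^2)$, and so
\[
u_1=a\eps+hb'(0)-\tfrac7{25}a^2\eps^2+O(h^{5/3}).
\]
We have $a\eps=\alpha d^{-2/3}$, and it remains to find $b'(0)$ for $\tau=0$.
Note that $F_0(0)=0$, $F_0'(0)=1/\pi$, and $(\log B)'(0)=-(1+s)/2$. The Poisson
formula reads
\[
K_0(x)=\frac1\pi\int_\R\frac{\sin x\cosh y}{\sin^2x+\sinh^2y}\Re F_0(iy)\,dy.
\]
Dividing by $x$ and letting $x\to0$ gives
\[
\pi K_0'(0)=\int_0^\infty\log\left(\frac{q(iy)}{1+y^2/\pi^2}\right)
\frac{\cosh y}{\sinh^2y}\,dy,\qquad
q(iy)=\frac{6(\sinh y-y)}{y^2\sinh y}.
\]
Integration by parts and a classical evaluation show that
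\[
\int_0^\infty\log\Big(1+\frac{y^2}{\pi^2}\Big)\frac{\cosh y}{\sinh^2y}\,dy
=\int_0^\infty\frac{2y\,dy}{(\pi^2+y^2)\sinh y}=\log4-1.
\]
Thus $\pi K_0'(0)=1-\kappa$ and $\pi b'(0)=-\kappa-(1+s)\pi/2$.
\end{proof}

For an integer $M\ge2$, write $w_M=\sum_{k=2}^{3M}\beta_kd^{-k/3}$. We will show
that
\begin{equation}\label{eq:goal}
\log(\bA_s(d)/R)=w_M+O(h^M)
\end{equation}
for every $M$. Theorem~\ref{thm:main} follows by exponentiating, since
$2\beta_4+2\beta_2^2=\frac{36}{25}\alpha^2$.

\subsection{The lower bound}\label{sec:lower}

\begin{proposition}\label{prop:lower}
For each $M\ge2$ and all large $d$, we have $\log(\bA_s(d)/R)\ge w_M-2h^M$.
\end{proposition}

\begin{proof}
Suppose this fails along a sequence $d\to\infty$. In each of these dimensions
take a radial extremal function $g$ with $\ft g=sg$ and $g(0)=0$, scaled so that
$G=G_g$ has $\|G\|_1=1$. Then $\int G=0$. Fix any $N\ge M+10$. By
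Lemma~\ref{lem:node}, $G\ge0$ on $[u_1-h^M,\infty)$ once $d$ is large.

For $0\le\lambda\le h^M$, the function
$e^{\lambda d/2}g(e^\lambda r)+e^{-\lambda d/2}g(e^{-\lambda}r)$ is again an
eigenfunction with eigenvalue $s$. It corresponds to
\[
e^{-\lambda d/2}G(u+\lambda)+e^{\lambda d/2}G(u-\lambda),
\]
which has integral zero and bounded $L^1$ norm. Both of its terms are nonnegative
on the support of $\mu$. Since $\mu(\{u_1\})\ge ch^{2/3}$,
Proposition~\ref{prop:sum} gives
\begin{equation}\label{eq:flat}
0\le G(u)\le h^{N-2}\qquad(|u-u_1|\le h^M).
\end{equation}

Now let $H_d(X)=\eps G(\eps X)$, which does not depend on $N$. Then
\[
H_d(X)=\frac1{2\pi i}\int_{\Re p=1}\cL G(hp/\eps)\,e^{pX}\,dp.
\]
By \eqref{eq:decay} and \eqref{eq:apriori}, the functions $\cL G(hp/\eps)$ are
locally uniformly bounded for $\Re p>0$, and at $p=1+it$ they are at most
$C(1+6\eps t^2)^{-c/\eps}$ in modulus. This bound decreases to $Ce^{-6ct^2}$ as
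$\eps\to0$. By Montel's theorem and dominated convergence, a subsequence of $H_d$
converges on compact subsets of $\R$, with all derivatives, to an entire function
$H$. Also $|H_d(X)|\le Ce^X$. The negative part of $H_d$ has integral $1/2$ and
is supported in $X\le a+1$, so $H$ is not identically zero.

On the other hand, $u_1/\eps\to a$. Given $k\ge0$, choose $N>kM+2$. Taking a
$k$th finite difference in \eqref{eq:flat} yields points $X_d\to a$ with
$H_d^{(k)}(X_d)=O(h^{N-2-kM})$. Thus $H^{(k)}(a)=0$ for every $k$, which is a
contradiction.
\end{proof}

\section{Airy functions and nearly extremal eigenfunctions}\label{sec:construction}

In this section we prove the upper bound in \eqref{eq:goal}. Fix $M\ge2$, let
$N=M+10$, and keep $\zeta$ as in Proposition~\ref{prop:sum}. We first write down
models $G_1$ and $G_2$ for $G_f$ and $sG_{\ft f}$, and then correct them to an
exact Fourier pair.

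\subsection{The model functions}

Let $u_*$ be the real point near $u_1$ where $\zeta+ah^{2/3}+h^M=0$. Then
$u_*>u_1$ and $u_*-u_1\asymp h^M$. Put
\[
\rho=\xi^2\,\frac{\zeta+ah^{2/3}+h^M}{(\zeta+ah^{2/3})^2},
\]
and define
\begin{alignat*}{3}
&Q_1=Q_2=-\frac{\cos\theta}{\sin^2\theta},&\qquad&\rho_1=\rho_2=\rho
&\qquad&\text{if $s=1$,}\\
&Q_1=\frac1{\cos\theta-1},\quad Q_2=\frac1{\cos\theta+1},&&\rho_1=\rho,\quad\rho_2=1
&&\text{if $s=-1$.}
\end{alignat*}
In both cases $Q_2=-Q_1^\sharp$. For $\ell=1,2$, let
\[
G_\ell=4\pi h^{-1/3}\Ai(Z)^2\,\frac{\xi\,Q_\ell\,\rho_\ell}{\varphi''\chi}
\Big(1+\sum_{k=1}^{3N}h^{k/3}e_{\ell,k}\Big),
\]
where the $e_{\ell,k}$ are even elements of $\cE$, to be chosen in
Lemma~\ref{lem:transform}. The apparent poles cancel, so $G_\ell$ is a
holomorphic function of $u$. For real $u$ we multiply it by a smooth cutoff with
values in $[0,1]$, equal to $1$ on $[V(\delta),v(2Y)]$ and supported in
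$[V(2\delta),v(3Y)]$, whose derivatives are bounded independently of $d$. We keep
the name $G_\ell$. Let
\[
W(u)=e^{-u}\quad(u\ge0),\qquad W(V(x))=e^{S(x)/h}\quad(0\le x<\pi).
\]

\begin{lemma}\label{lem:model}
For large $d$, the following hold on the real line.
\begin{enumerate}
\item If $\rho_\ell=\rho$, then $(u-u_*)G_\ell(u)\ge0$ everywhere, and
$|G_\ell(u)|\ge ch^{-5/3}(u_*-u)$ on $[0,u_*]$. If $\rho_\ell=1$, then
$G_\ell\ge0$ and $G_\ell(u_1)=0$. In both cases $G_\ell(u_j)=0$ for $j\ge2$, and
$|G_\ell|\ge cW$ on $[V(\delta),0]$.
\item For each $j\ge0$, we have $|h^jG_\ell^{(j)}(u)|\le C_jh^{-2}W(u)$ if
$u\le0$, and $|h^jG_\ell^{(j)}(u)|\le C_jh^{-2}e^{-y/4}$ if $u=v(y)$ with
$y\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the support of the cutoff, the last factor of $G_\ell$ is $1+o(1)$ and
$\xi/(\varphi''\chi)$ is positive. Moreover $\xi^2Q_\ell<0$ when
$\rho_\ell=\rho$, and $Q_\ell>0$ otherwise. This gives the signs and zeros. The
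bound on $[0,u_*]$ follows from \eqref{eq:monotone}, because $\Ai(Z)/(Z+a)$ has
no zero on $[-a,0]$. For $u=V(x)$ with $0\le x\le2\delta$, we have
$\zeta=\xi^2+O(h)$, so $Z\ge-o(1)$ and $\Re\Theta=-S(x)/h+O(1)$. Hence
$\Ai(Z)^2\ge ch^{1/3}W$ there, which completes (1).

For (2), apply Cauchy's estimates, before the cutoff, on the disk of radius
$h\jy^{-C}$ about $u$ (with $y=0$ if $u\le0$). On this disk $\Re\Theta$ varies by
$O(1)$, and $\Re\Theta\ge0$ at its center. By \eqref{eq:crude}, on the disk
$G_\ell$ is $O(h^{-5/3}W(u))$ if $u\le0$, and $O(h^{-5/3}\jy^Ce^{-y/2})$ if
$u=v(y)$. Here we used that $Q_\ell$ decays like $e^{-y}$ and
$1/\chi=O(e^{y/2})$.
\end{proof}

The functions $U_\ell=\cL G_\ell/\Phi$ are holomorphic for $|x|<\pi$. The next
lemma says that $U_1$ and $sU_2^\sharp$ are close to two pieces of a single
function.

\begin{lemma}\label{lem:transform}
One can choose the $e_{\ell,k}$, and families $\widetilde K_k$ as in
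Lemma~\textup{\ref{lem:split}}, so that
\[
U_*=\sqrt{2\pi h}\,\frac{Q_1}{T}\Big(1+\sum_{k=1}^{3N}h^{k/3}\widetilde K_k\Big)
\]
satisfies $|U_1-U_*|+|U_2-sU_*^\sharp|\lesssim h^{N+1/2}$ for
$\sigma\le x\le4\sigma$ and $|y|\le Y$. The function $U_*$ is holomorphic for
$0<x<\pi$, and $U_*\lesssim h^{1/2}$ for $\sigma\le x\le\pi-\sigma$ and all $y$.
\end{lemma}

\begin{proof}
We may assume $y\ge0$. Substitute $u=V(t)$ in $\cL G_\ell$, where $t$ runs from
$2\delta$ to $0$ and then to $3iY$. We can deform this path to the one in
Lemma~\ref{lem:paths}(2), since the cutoff is $1$ on the part that moves. Thus
\[
e^{-\varphi(\theta)/h}\cL G_\ell(\theta)=\int e^{-\Psi(\theta,t)/h}P_\ell(t)V'(t)\,dt,
\qquad P_\ell=e^{-S/h}G_\ell.
\]
On the path $\Re\xi\ge0$, so $\Re(\Theta+S/h)\lesssim1$, and \eqref{eq:crude}
gives $|P_\ell|\le h^{-2}\exp(Y^C)$. Near the saddle point, \eqref{eq:Ai2} shows
that $P_\ell$ is $e^{-b}Q_\ell/(\varphi''\chi)$ times a series in $h^{1/3}$ with
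constant term $1$ and coefficients in $\cM$. The logarithmic derivative of this
leading factor also lies in $\cM$. By \eqref{eq:lap2}, Stirling's series, and
\eqref{eq:T2},
\[
\frac{U_\ell}{\sqrt{2\pi h}}\sim\frac{Q_\ell}{T}
\Big(1+\sum_{k\ge1}h^{k/3}(e_{\ell,k}+F_{\ell,k})\Big),
\]
where $F_{\ell,k}\in\cM$ involves $e_{\ell,j}$ only for $j<k$, and $e_{\ell,k}=0$
for $k>3N$.

Recursively apply Lemma~\ref{lem:split} with even parity to $F_{1,k}$ and
$F_{2,k}$. Call the result $\widetilde K_k$, and set
$e_{1,k}=\widetilde K_k-F_{1,k}$ and $e_{2,k}=\widetilde K_k^\sharp-F_{2,k}$. The
first assertion follows, because $s(Q_1/T)^\sharp=Q_2/T$. The others follow from
\eqref{eq:T}. Note that when $s=1$, the zero of $B$ at $\pi/2$ is canceled by
that of $Q_1$.
\end{proof}

\subsection{An exact Fourier pair}

Choose an integer $m$ with $Y^m\ge d^{N+3}$, and let
\[
\omega(\theta)=\exp\big({-(\theta-\pi/2)^{4m}}/Y^{2m}\big).
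\]
Then $\omega=\omega^\sharp$. For $-1\le x\le\pi+1$ it is bounded,
$|\omega-1|\le C\jy^{4m}Y^{-2m}$, and $|\omega|\le\exp(-|y|^{2m}/2)$ when
$|y|\ge Y$.

\begin{lemma}\label{lem:glue}
There is a function $U$, holomorphic and $O_d(\jy^{-2})$ for $-h\le x\le\pi+h$
and real on the real axis, such that $|U-\omega U_*|\le Ch^N\jy^{-2}$ for
$2\sigma\le x\le\pi-2\sigma$, and
\[
|I[U]-G_1|+|I[sU^\sharp]-G_2|\le Ch^{N-1}W\qquad\text{on $[V(3\sigma),\infty)$.}
\]
\end{lemma}

\begin{proof}
On the strip $\sigma\le x\le4\sigma$, let $J_1=\omega(U_1-U_*)$ and
$J_2=\omega(U_2-sU_*^\sharp)$. Then $J_\ell\lesssim h^{N+1/2}\jy^{-2}$. For
$|y|\le Y$ this is Lemma~\ref{lem:transform}, and for $|y|\ge Y$ the decay of
$\omega$ overwhelms the trivial bound $|U_\ell|\le(2+|y|)^{Cd}$. Cauchy's formula
gives $J_\ell=J_\ell^-+J_\ell^+$, where
\[
J_\ell^-(\theta)=\int_{\Re t=4\sigma}\frac{J_\ell(t)e^{(t-\theta)^2}}{t-\theta}\frac{dt}{2\pi i},
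\qquad
J_\ell^+(\theta)=-\int_{\Re t=\sigma}\frac{J_\ell(t)e^{(t-\theta)^2}}{t-\theta}\frac{dt}{2\pi i}.
\]
These are holomorphic for $x<4\sigma$ and $x>\sigma$, respectively. They are
$O(h^N\jy^{-2})$ for $-1\le x\le3\sigma$ and $2\sigma\le x\le\pi+1$,
respectively. For $\sigma<x<\pi-\sigma$, define
\[
U=\omega U_*+J_1^++s(J_2^+)^\sharp.
\]
For $\sigma<x<4\sigma$ we then have
\[
U=\omega U_1-J_1^-+s(J_2^+)^\sharp,\qquad
sU^\sharp=\omega U_2-J_2^-+s(J_1^+)^\sharp,
\]
and these formulas continue $U$ to $-1<x<\pi+1$.

To estimate $I$ at $u=V(x)$ with $0\le x\le3\sigma$, integrate over the line with
real part $x$. For $u\ge0$ use the line $x=-h$, where
$|\Phi|\le Ce^{v(y)}\jy^{-1/2}\le C$. In both cases
\begin{equation}\label{eq:kernel}
|\Phi(\theta)e^{\theta u/h}|\le CW(u),
\end{equation}
so the terms $J_\ell^\pm$ contribute $O(h^{N-1}W)$. On the same lines,
Lemma~\ref{lem:model}(2) and integration by parts give
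\[
|\cL G_\ell(\theta)|\le Ch^{-2}\jy^{-4m-2}e^{\varphi(x)/h};
\]
here we use $S(t)-xV(t)\le\varphi(x)$ for $x,t\in[0,\pi)$, which holds by
convexity of $\varphi$. Therefore
\[
I[\omega U_\ell]-G_\ell=\frac1{2\pi ih}\int(\omega-1)\,\cL G_\ell\,e^{\theta u/h}\,d\theta
=O(h^{-3}Y^{-2m}W)=O(h^NW).\qedhere
\]
\end{proof}

These errors could make our functions negative near the double roots, or far from
the origin. We will cover them with a small multiple of a positive function.

\begin{lemma}\label{lem:positive}
Let $U_0=\eps p^{-1}(1+p)^{-2}$, where $p=\eps(\theta/h+1/2)$. Then
$|U_0|\le C\jy^{-2}$ for $x\ge0$, and
\[
ce^{-u/2}\le I[U_0+sU_0^\sharp](u)\le Ce^{-u/2}\qquad(u\ge0).
\]
\end{lemma}

\begin{proof}
The first bound is immediate. On $x=-h$ we have
$U_0^\sharp=O(\eps h\jy^{-3})$, so $I[U_0^\sharp]=O(\eps e^{-u})$. Next, with
$X=u/\eps$,
\[
e^{u/2}I[U_0](u)=\frac1{2\pi i}\int\frac{\Phi\,e^{pX}}{p(1+p)^2}\,dp,
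\]
along the imaginary axis indented to the right of $0$. As a function of $p$, the
factor $\Phi$ is uniformly bounded on that axis, and it tends to $e^{p^3/12}$
locally uniformly in the plane. Split $\Phi-e^{p^3/12}$ into its value at $0$ and
a function vanishing at $0$. The first part contributes
$o(1)(1-(1+X)e^{-X})$, and the second contributes $o(1)$ by dominated
convergence. Thus the integral converges, uniformly for $X\ge0$, to
\[
H_0(X)=\frac1{2\pi i}\int\frac{e^{p^3/12+pX}}{p(1+p)^2}\,dp.
\]
The function $H_0$ is continuous, and it tends to $1$ as $X\to\infty$ by the same
splitting and the Riemann--Lebesgue lemma. The standard identity
\[
\int_\R\Ai(-X)^2e^{-pX}\,dX=\frac{e^{p^3/12}}{2\sqrt{\pi p}}\qquad(\Re p>0)
\]
shows that $H_0$ is the convolution of $2\Ai(-X)^2$ with the functions $X^{-1/2}$
and $Xe^{-X}$ on $(0,\infty)$. Hence $H_0>0$, and the lemma follows.
\end{proof}

Let $\widetilde U=U+h^{N-2}(U_0+sU_0^\sharp)$. On the line $x=3\sigma$, both
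$\widetilde U$ and $\widetilde U^\sharp$ are bounded. By \eqref{eq:decay},
$I[\widetilde U]$ and $I[\widetilde U^\sharp]$ therefore have negligible mass on
$u\le V(3\sigma)$. They are integrable on the rest of $\R$ by the last two
lemmas. Lemma~\ref{lem:mellin}(2) now gives a radial function $f$ with
$G_f=I[\widetilde U]$ and $G_{\ft f}=I[\widetilde U^\sharp]$. By
Lemmas~\ref{lem:glue} and~\ref{lem:positive} and \eqref{eq:kernel}, the errors
$\Delta_1=G_f-G_1$ and $\Delta_2=sG_{\ft f}-G_2$ satisfy
\begin{equation}\label{eq:errors}
\begin{aligned}
0<\Delta_\ell(u)&\le Ch^{N-2}e^{-u/2}&&(u\ge0),\\
|\Delta_\ell(u)|&\le Ch^{N-3}W(u)&&(V(3\sigma)\le u\le0).
\end{aligned}
\end{equation}
In particular, $\|G_f\|_1+\|G_{\ft f}\|_1\le Ch^{-2}$.

\subsection{The upper bound}

Let $g=f+s\ft f$. Then $\ft g=sg$, and $G_g>0$ on $[u_*,\infty)$ by
Lemma~\ref{lem:model} and \eqref{eq:errors}. We find the sign of its integral
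from the summation formula.

The atom of $\mu$ at $u_1$ contributes at most
$-ch^{2/3}h^{M-5/3}=-ch^{M-1}$ to $\int(G_1+G_2)\,d\mu$, and the other atoms
contribute nothing. The continuous part of $\mu$ contributes a negligible amount
by Lemma~\ref{lem:model}(2), since its density at $v(y)$ is negligible for
$y\le Y/4$. The errors $\Delta_\ell$ contribute $O(h^{N-3})$, because
$\sum c_j\lesssim h^{-1/3}$. Proposition~\ref{prop:sum} therefore gives
\begin{equation}\label{eq:negative}
\int_\R G_g\,du\le-ch^{M-1}+Ch^{N-3}<0.
\end{equation}
Thus $sg(0)=\ft g(0)<0$, so $g\in\A_s(d)\setminus\{0\}$ and
$\bA_s(d)\le Re^{u_*}$. Since $u_*=w_M+O(h^M)$, this bound and
Proposition~\ref{prop:lower} prove \eqref{eq:goal}, and with it
Theorem~\ref{thm:main}.

\section{The linear programming bound}\label{sec:LP}

To prove Theorem~\ref{thm:LP}, take $s=-1$ in Section~\ref{sec:construction} and
let $F=-f$. We already know that $F(r)\le0$ for $r\ge Re^{u_*}$ and $\ft F(r)>0$
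for $r\ge R$. It remains to prove that $\ft F$ is also positive at smaller radii.

\begin{lemma}\label{lem:middle}
We have $G_F>0$ on $[-\log10,u_*-h]$, and $G_{\ft F}>0$ on $[-\log10,\infty)$.
Furthermore, $\int G_F>\int G_{\ft F}\ge h$.
\end{lemma}

\begin{proof}
For $u\ge V(3\sigma)$, the signs follow from Lemma~\ref{lem:model}(1) and
\eqref{eq:errors}. Otherwise $u=V(x)$ with $3\sigma\le x\le x_0$, where $x_0<\pi$
is defined by $V(x_0)=-\log10$. Compute $I[\widetilde U]$ and
$I[\widetilde U^\sharp]$ on the vertical line through $x$. There
$\Re\Psi(x+iy,x)\le-xv(y)$ by \eqref{eq:decay}, so Laplace's method applies as in
\eqref{eq:lap1}. Within $\sigma/2$ of this line and of its image under $\sharp$,
we have $\widetilde U=\omega U_*+O(h^{N-2})\lesssim h^{1/2}$. Hence, uniformly in
$x$,
\[
\frac{G_F(u)}{W(u)}=\frac{-Q_1(x)}{T(x)\sqrt{(1-x/\pi)\varphi''(x)}}+o(1),
\]
and the same holds for $G_{\ft F}$ with $Q_2$ in place of $-Q_1$. Both $-Q_1(x)$
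and $Q_2(x)$ are at least $1/2$, and the denominator is positive and bounded. So
both functions are positive.

Since $W\ge c$ on $[-\eps,0]$, we have $G_{\ft F}\ge c$ there. The mass of
$G_{\ft F}$ on $u\le-\log10$ is negligible, and hence $\int G_{\ft F}\ge h$.
Finally, \eqref{eq:negative} says that $\int G_F>\int G_{\ft F}$.
\end{proof}

\begin{lemma}
We have $\ft F(w)>0$ for $0\le w\le R/10$.
\end{lemma}

\begin{proof}
Let $\nu=d/2-1$ and $\cJ(t)=\Gamma(\nu+1)(2/t)^\nu J_\nu(t)$, where $J_\nu$ is
the Bessel function. Then
\[
\ft F(w)=|S^{d-1}|\int_\R G_F(u)\psi(u)\,du,\qquad\psi(u)=\cJ(2\pi wRe^u).
\]
We use the classical facts \cite{W} that $|J_\nu|\le1$ and
$\cJ(t)=\prod_k(1-t^2/j_k^2)$, where $j_k>\nu$ and $\sum_kj_k^{-2}=1/(2d)$. They
show that $\cJ$ is positive and decreasing on $[0,\nu]$. For $t\le\nu/2$ they
give $\cJ(t)\ge e^{-t^2/d}$ and $|t\cJ'(t)/\cJ(t)|\le d$, and for $t\ge\nu$ they
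give $|\cJ(t)|\le\Gamma(\nu+1)(2/\nu)^\nu\le e^{-d/10}$.

Since $2\pi wRe^{u_*}\le d/10$, the number $\psi_*=\psi(u_*)$ is at least
$e^{-d/100}$. Therefore $\psi_*\le\psi\le1$ to the left of $u_*$, while
$\psi\le\psi_*$ to the right. By Lemma~\ref{lem:middle}, the product
$G_F(\psi-\psi_*)$ is nonnegative outside two intervals. On $[u_*-h,u_*]$, we
have $G_F\ge-Ch^{N-2}$ by \eqref{eq:errors}, and $\psi\le e^\pi\psi_*$. On
$(-\infty,-\log10]$, the inequality $\|F\|_\infty\le\|\ft F\|_1$ gives
\[
\int_{-\infty}^{-\log10}|G_F|\,du\le\vol\big(B^d_{R/10}\big)\|G_{\ft F}\|_1
\le Ch^{-2}\Big(\frac{2e}{100\pi}\Big)^{d/2}\le e^{-d},
\]
where $B^d_r$ is a ball of radius $r$. Altogether,
\[
\int G_F\psi=\psi_*\int G_F+\int G_F(\psi-\psi_*)
\ge\psi_*(h-Ch^{N-1})-e^{-d}>0.\qedhere
\]
\end{proof}

Thus $\ft F\ge0$ everywhere, and $\ft F(0)>F(0)>0$ by Lemma~\ref{lem:middle}.
Define $\lambda>1$ by $\lambda^d=\ft F(0)/F(0)$. The function
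$F(\lambda r)/F(0)$ is admissible for the linear programming bound, so
\[
\bA_-(d)\le\rLP(d)\le Re^{u_*}=\bA_-(d)\big(1+O(h^M)\big).
\]
As $M$ is arbitrary, this proves the first assertion of Theorem~\ref{thm:LP}. The
second follows from
\[
d\log(\rLP(d)/R)=\alpha d^{1/3}-\kappa+O(d^{-1/3})
\]
and $\vol(B^d_{R/2})=(1+O(1/d))(\pi d)^{-1/2}(e/2\pi)^{d/2}$.

\section{Numerical evidence and open problems}\label{sec:numerics}

Table~\ref{table:data} compares Theorem~\ref{thm:main}, truncated after the term
in $d^{-1/3}$, with exact values and numerical upper bounds from
\cite[Section~4]{CG}. The agreement is reasonable even in these small dimensions.
Neither the table nor the decimal values of $\alpha$ and $\kappa$ are used in the
proofs.

\begin{table}[ht]
\caption{Values of $\bA_s(d)$ from \cite{CG} and from the truncated expansion.}
\label{table:data}
\begin{tabular}{cccccc}
\toprule
\multicolumn{3}{c}{$s=1$}&\multicolumn{3}{c}{$s=-1$}\\
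\cmidrule(r){1-3}\cmidrule(l){4-6}
$d$&\cite{CG}&expansion&$d$&\cite{CG}&expansion\\
$12$&$\sqrt2$&$1.405$&$8$&$\sqrt2$&$1.454$\\
$28$&$1.985$&$1.973$&$24$&$2$&$2.014$\\
$32$&$2.100$&$2.088$&$28$&$2.116$&$2.128$\\
\bottomrule
\end{tabular}
\end{table}

Our results are asymptotic. They give no new exact value in any fixed dimension,
and we do not claim that the series in Theorem~\ref{thm:main} converges.
Proposition~\ref{prop:sum} is an approximate form of the sharp summation formulas
conjectured in \cite[Conjecture~2.5]{CG}, and Theorem~\ref{thm:LP} proves the
equality $\rLP(d)=\bA_-(d)$ to all orders in $1/d$. The exact versions of both
conjectures remain open. To reach them by this method, one would need to control
the roots at arbitrarily large radii, where our construction uses a cutoff.

\end{document}
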